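# $Y_{L,M,N}$ algebras: cosets, Miura operators, and triality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Feigin–Semikhatov coset theorem from $\widehat{s\ell}(n|1)/\widehat{g\ell}(n)$ to the cosets $Y_{L,M,N}$ of hook-type W superalgebras by $\widehat{g\ell}(M|L)$. For all labels and all irrational levels, the coset is generated by the coefficients of a factored pseudodifferential operator in $L+M+N$ free bosons. This proves the Gaiotto–Rapčák triality, previously known when one label is zero. When a label is zero, we also show that the algebra is the entire centralizer of the $\mathcal U_qs\ell(N|L)$ screenings, for every simple root system.

## 1. Introduction

The coset $\widehat{s\ell}(n|1)/\widehat{g\ell}(n)$ belongs to a family of vertex algebras with three integer labels. Feigin and Semikhatov [FS] outlined an identification of this coset with the Heisenberg coset of $\mathscr W^{(2)}_n$. They defined the latter algebra by screenings and wrote its generating currents in factored form. We prove a theorem of this kind for the whole family.

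Throughout, $\psi\in\mathbb C\setminus\mathbb Q$ and $\kappa=\psi-1$. For a superspace $V$ of superdimension $t$, let $\widehat{g\ell}(V)_\psi$ be the universal affine vertex superalgebra with the form $(\psi-t)\operatorname{str}XX'+\operatorname{str}X\operatorname{str}X'$. Its matrix of currents is denoted by $E$. We use the following algebras.

- $\mathcal A_0(V)$ is the tensor product of $\widehat{g\ell}(V)_\psi$ with free fields $\beta$ (a column, transforming as $V$) and $\gamma$ (a row), where $\gamma_p(z)\beta_q(w)\sim\delta_{pq}/(z-w)$. Even directions of $V$ give bosons and odd directions give fermions.
- For $n\ge1$, $\mathcal A_n(V)$ is the Drinfeld–Sokolov reduction of $\widehat{g\ell}(V\oplus\mathbb C^n)_\psi$ for the nilpotent that is zero on $V$ and a Jordan block on $\mathbb C^n$.

Each of these contains currents $\mathcal J$ generating $\widehat{g\ell}(V)_\kappa$. In $\mathcal A_0(V)$, they are $\mathcal J=E+\beta\gamma$. Let $Y_n(V)$ be the commutant of $\mathcal J$ in $\mathcal A_n(V)$. The algebras of Gaiotto and Rapčák [GR], in their coset form, are
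$$Y_{L,M,N}[\psi]=Y_{N-M}(\mathbb C^{M|L})\quad(N\ge M),\qquad Y_{L,M,N}[\psi]=Y_{L,N,M}[1-\psi]\quad(N<M).$$

Put $(h_1,h_2,h_3)=(1,-\psi,\kappa)$. For a word $\mathbf c=c_1\dots c_r$ in the letters $1,2,3$, let $\pi_{\mathbf c}$ be the Heisenberg vertex algebra with
$$a_i(z)\,a_j(w)\sim-\frac{h_1h_2h_3}{h_{c_i}}\,\frac{\delta_{ij}}{(z-w)^2}.$$
We write $3^n$ for the word with $n$ letters $3$.

**Factored currents.** Let $\nabla=\partial-\mathsf L_{-1}$, where $\mathsf L$ is the Sugawara field of $\mathcal J$. The maximally asymmetric realization in [FS, Theorem 1.1] extends as follows.

**1.1. Theorem.** *The algebra $\mathcal A_n(V)$ embeds in $\pi_{3^n}\otimes\mathcal A_0(V)$. For $n\geq1$, it is freely generated by $\mathcal J$, the multiplets*
$$\mathcal E=\beta,\qquad \mathcal F=(\kappa\nabla+a_1)\cdots(\kappa\nabla+a_n)\gamma,$$
*and the fields $U_1,\dots,U_n\in Y_n(V)$ defined in (2.6).*

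**$Y_{L,M,N}$ from a Miura operator.** Set $(\partial+u)^\nu=\sum_{k\ge0}\binom\nu k\bigl((\partial+u)^k1\bigr)\partial^{\nu-k}$. The Miura operator of Procházka and Rapčák [PR] is the normal-ordered product
$$\mathcal L_{\mathbf c}=(\partial+a_1/h_3)^{h_{c_1}/h_3}\cdots(\partial+a_r/h_3)^{h_{c_r}/h_3}.\tag{1.1}$$
Let $\mathcal M_{\mathbf c}\subset\pi_{\mathbf c}$ be the vertex subalgebra generated by its coefficients. Our main result is the following.

**1.2. Theorem.** *Let $L,M,N\ge0$, and let $\mathbf c$ be any word containing the letters $1,2,3$ respectively $L,M,N$ times. For every $\psi\notin\mathbb Q$, there is an isomorphism of graded vertex algebras*
$$Y_{L,M,N}[\psi]\cong\mathcal M_{\mathbf c}.$$
*Moreover, triality holds for all labels:*
$$Y_{L,M,N}[\psi]\cong Y_{M,L,N}[1/\psi]\cong Y_{L,N,M}[1-\psi].$$

Triality was conjectured in [GR], and the Miura description was proposed in [PR]. The case of two zero labels consists of Feigin–Frenkel duality and the coset theorem of [ACL]. Creutzig and Linshaw [CL] proved triality at generic level when one label is zero. Their result includes the coset theorem of [FS]. It relies on the simplicity of the cosets, which fails when all three labels are positive. The general case is recorded as open in [CKLSS, Conjecture 2.2]. Our proof uses neither the simplicity of the cosets nor the universal algebra $\mathcal W_\infty$.

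**$Y_{L,0,N}$ as a centralizer of $\mathcal U_qs\ell(N|L)$.** Words in the letters $1$ and $3$ label the simple root systems of $s\ell(N|L)$. The corresponding screenings [FS, BFM, LS] are
$$S_i=\oint\exp\Bigl(h_2^{-1}\!\int(a_i-a_{i+1})\Bigr),\qquad 1\le i<r.\tag{1.2}$$

**1.3. Theorem.** *For every word $\mathbf c$ in the letters $1,3$ and every $\psi\notin\mathbb Q$, the joint kernel of the $S_i$ in $\pi_{\mathbf c}$ equals $\mathcal M_{\mathbf c}$. In particular, all simple root systems of $s\ell(N|L)$ give the same algebra $Y_{L,0,N}[\psi]$.*

For $s\ell(n|1)$, screening descriptions of these cosets at generic level were used in [CGN]. Independence of the root system is the question raised in [FS, footnote 3].

To recover [FS, Theorem 1.2], take $\mathbf c=1^{n-m}\,3\,1^m$. Then (1.2) are the screenings of $\mathscr W^{(2)}_{n[m]}(k)$ with $k+n-1=-1/\psi$. The algebra $Y_{n,0,1}[\psi]$ is a Heisenberg algebra times $\widehat{s\ell}(n|1)_{k'}/\widehat{g\ell}(n)_{k'}$, where the unshifted level $k'$ satisfies $k'+n-1=-\psi$. Thus $(k+n-1)(k'+n-1)=1$.

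Section 2 proves Theorem 1.1 and builds a pseudodifferential operator from the product $\mathcal F(x)\cdot\mathcal E(y)$. Section 3 shows that its coefficients generate the coset and that it factors when $V$ splits, which gives Theorem 1.2. Section 4 proves Theorem 1.3. The Appendix contains the low-rank calculations. It also shows that the three-letter analogue of Theorem 1.3 is false.

## 2. Hook-type algebras from factored currents

Formulas are written in matrix notation, as if $V$ were even. They involve only permutations and contractions of indices and are read with the Koszul sign rule. A closed index loop contributes the superdimension. For example, $\gamma(x)\cdot\beta(y)\sim t/(x-y)$. Products of free fields at one point are Wick ordered.

### 2.1. Irrational levels

Let $\mathfrak g$ be a direct sum of general linear superalgebras, and let $\Omega$ be its Casimir element for the supertrace form. Let $\mathfrak g_-$ be the span of the modes $X_m$ with $m<0$. A vector is *primary* if all $X_m$ with $m>0$ kill it.

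Call a module *integral* if its weight grading is bounded below and $\Omega$ acts locally finitely with integer eigenvalues. The condition on $\Omega$ holds if the diagonal matrices act with integer weights and a Borel subalgebra acts locally finitely. This covers all the modules used below.

**2.1.1. Lemma.** *Let $\mathcal P$ be an integral module at an irrational level, and let $\mathcal P^{\rm pr}$ be its primary subspace. Then $\mathcal P=\mathcal P^{\rm pr}\oplus\mathfrak g_-\mathcal P$, and $\mathcal P$ is induced from $\mathcal P^{\rm pr}$. The projection $\Pi$ onto $\mathcal P^{\rm pr}$ commutes with $\mathfrak g$ and with all module homomorphisms.*

*Proof.* Let $\kappa$ be the level. The Sugawara operator $\mathsf L_0$ acts as $\Omega/2\kappa$ both on $\mathcal P^{\rm pr}$ and on $\mathcal P/\mathfrak g_-\mathcal P$. By induction on the weight, it is locally finite, with eigenvalues in $\frac1{2\kappa}\mathbb Z+j$ for $j=0,1,2,\dots$. These sets are disjoint, so they give a decomposition $\mathcal P=\bigoplus_{j\geq0}\mathcal P^{[j]}$.

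The mode $X_m$ lowers $j$ by $m$. Hence $\mathcal P^{[0]}=\mathcal P^{\rm pr}$ and $\bigoplus_{j>0}\mathcal P^{[j]}=\mathfrak g_-\mathcal P$. The map from the induced module is onto, and its kernel has no primary vectors, so it is an isomorphism. ∎

In particular, a module induced from a simple $\mathfrak g$-module is simple.

Write $[v]$ for the class of $v$ modulo $\mathfrak g_-\mathcal P$, identified with $\Pi v$. A product of fields inside brackets is applied to the vacuum. For primary fields $\phi_j$ and $m\geq1$, the Ward identity is
$$\Bigl[(X_{-m}v)(z)\prod_j\phi_j(z_j)\Bigr]=-\sum_j(z_j-z)^{-m}\bigl[v(z)\cdots(X\phi_j)(z_j)\cdots\bigr].\tag{2.1}$$
The operator $\nabla$ commutes with the currents, so it preserves primary vectors. By (2.1), replacing $\phi_i$ by $\nabla\phi_i$ in $[\prod_j\phi_j(z_j)]$ amounts to applying the Knizhnik–Zamolodchikov operator
$$\nabla_i=\partial_{z_i}-\frac1\kappa\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j}.\tag{2.2}$$

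### 2.2. Realization

Let $V=V'\oplus V''$. Take matrices of free fields with $C_{ai}(z)B_{jb}(w)\sim\delta_{ab}\delta_{ij}/(z-w)$, where $i,j$ refer to $V'$ and $a,b$ refer to $V''$. The parabolic Wakimoto realization of Feigin and Frenkel (see [BF]) is
$$E\longmapsto\begin{pmatrix}E'+BC&B\\ E''C-CE'-CBC-(\psi-t)\partial C&\ \ E''-CB\end{pmatrix}.\tag{2.3}$$
Here $E'$ and $E''$ generate $\widehat{g\ell}(V')_\psi$ and $\widehat{g\ell}(V'')_\psi$. The verification by Wick's theorem involves dimensions only through closed loops, so it applies to superspaces. The map is injective by Lemma 2.1.1.

Now let $n\geq1$ and divide $V\oplus\mathbb C^n$ into the ordered blocks $V\oplus\mathbb Ce_n,\ \mathbb Ce_{n-1},\dots,\mathbb Ce_1$. This defines an even good grading, which we call the *degree*. We compute $\mathcal A_n(V)$ with this grading; the algebra does not depend on the choice (see [G, §2.1]). Let $\mathfrak l$ and $\mathfrak n$ be the parts of zero and positive degree.

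The BRST differential is $d=d_0+d_1$. Here $d_0$ is the standard differential for $\mathfrak n$, and $d_1=\sum_{i<n}\oint\varphi_i$, where $\varphi_i$ is the ghost dual to the matrix unit $e_i\mapsto e_{i+1}$. We use two facts from [KW, §4]; see also [G, §2.2].

(a) The cohomology of $d$, and likewise of $d_0$, is computed by the subalgebra $\mathcal C$ generated by the ghosts dual to $\mathfrak n$ and the ghost-corrected currents of degree $\le0$. The degree-zero part of $\mathcal C$ is $\widehat{\mathfrak l}_\psi$, and $d_0$ vanishes on it.

(b) The algebra $\mathcal A_n(V)=H^0(\mathcal C,d)$ is freely generated by fields indexed by a homogeneous basis of the centralizer of the nilpotent. An element of degree $-j$ gives a field of weight $j+1$.

Call the eigenvalue of $\mathrm{id}_V$ the *charge*. The generators in (b) are $\mathcal J$, one field of charge $0$ in each weight $1,\dots,n$, a multiplet of charge $1$ and weight $1$, and a multiplet of charge $-1$ and weight $n$.

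Apply (2.3) to the first block, renaming $(B,C,E'')$ as $(\beta,\gamma,-a_n)$. Let $-a_i$ be the current of the block $\mathbb Ce_i$ for $i<n$. This embeds
$$\widehat{\mathfrak l}_\psi=\pi_{3^{n-1}}\otimes\mathcal A_1(V)\ \subset\ \pi_{3^n}\otimes\mathcal A_0(V).$$
We have $\kappa\nabla\gamma=(\kappa-t)\partial\gamma+\gamma E+(\gamma\cdot\beta)\gamma$. Therefore the currents of $\mathcal A_1(V)$ become
$$\begin{pmatrix}\mathcal J&\beta\\-(\kappa\nabla+a_n)\gamma&\ \ -a_n-\gamma\cdot\beta\end{pmatrix}.\tag{2.4}$$

For generic levels, the next lemma is a case of Genra's theorem [G]. We need it at every irrational level.

**2.2.1. Lemma.** *Projection to degree zero identifies $\mathcal A_n(V)$ with $\widehat{\mathfrak l}_\psi\cap\bigcap_{i<n}\ker S_i$.*

*Proof.* We first compute the $d_0$-cohomology $H$. Give the currents weight $1$ and the ghosts of $\mathcal C$ weight $0$. The corresponding total conformal vector is $d_0$-closed and has degree zero, so its class lies in $\widehat{\mathfrak l}_\psi$.

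Let $v$ be the difference between this class and the Sugawara vector of $\mathfrak l$. Then $v_{(0)}X=v_{(1)}X=0$ for all currents $X$. By skew-symmetry, $X_0v=X_1v=0$, and $X\mapsto X_2v$ is an invariant functional on $\mathfrak l$. The level form is nondegenerate, so $v-\partial\eta$ is primary for some central $\eta\in\mathfrak l$. Lemma 2.1.1 gives $v=\partial\eta$.

Thus $\partial=\mathsf L_{-1}$ on $H$, and the weight of a primary vector is an eigenvalue of $\Omega/2\psi-\eta_0$. Applying this to the classes of the $\varphi_i$, which have weight zero, shows that all roots take values in $\psi^{-1}\mathbb Q$ on $\eta$. Every primary vector therefore has weight in $\mathbb Z\cap\psi^{-1}\mathbb Q=\{0\}$. So $H$ is induced from its weight-zero part $H^\bullet(\mathfrak n,\mathbb C)$.

In particular, $H^0=\widehat{\mathfrak l}_\psi$, and $H^1=\bigoplus_{i<n}\mathbb V_i$ lies in degree $-1$. Here $\mathbb V_i$ is the simple module generated by $\varphi_i$.

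The operator $d_1$ lowers both degree and weight by one. The top-degree component of a $d$-cocycle in $\mathcal C^0$ is $d_0$-closed, so the projection is injective. An element $v_0\in\widehat{\mathfrak l}_\psi$ extends to a $d$-cocycle exactly when $d_1v_0$ vanishes in $H^1$, because the later obstructions have degree $\le-2$. This condition says that $(\varphi_i)_{(0)}v_0=0$ in $\mathbb V_i$ for each $i$.

Let $\sigma_i$ be the Fock vector whose field is the integrand of $S_i$. By (2.4), $\varphi_i\mapsto\sigma_i$ defines an embedding of $\mathbb V_i$ in the corresponding free-field module. For $i=n-1$, the top of $\mathbb V_i$ maps onto the span of $\sigma_i$ and the $\gamma_p\sigma_i$. In $\mathsf L_{-1}\sigma_i$ the terms $\gamma\cdot\beta$ cancel, leaving $\psi^{-1}(a_{i+1}-a_i)_{-1}\sigma_i=\partial\sigma_i$. So the embedding commutes with $\partial$. By skew-symmetry, it sends $(\varphi_i)_{(0)}v_0$ to $\pm S_iv_0$. ∎

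### 2.3. The product $\mathcal F(x)\cdot\mathcal E(y)$

From now on, $\mathfrak g=g\ell(V)$ acts through $\mathcal J$, and $s=t/\kappa$. The number $s$ is zero or irrational. By Lemma 2.1.1,
$$Y_n(V)=\bigl(\mathcal A_n(V)/\mathfrak g_-\mathcal A_n(V)\bigr)^{\mathfrak g}.$$

Define $w_k\in Y_0(V)$ by
$$W(x,y)=[\gamma(x)\cdot\beta(y)]=\frac t{x-y}+\sum_{k\ge0}w_k(x)(x-y)^k,$$
where $w_k(x)=e^{x\partial}w_k$. Set
$$\mathcal L_V=\partial^{-s}+\frac1\kappa\sum_{k\ge0}(s+1)\cdots(s+k)\,w_k\,\partial^{-s-k-1},\tag{2.5}$$
$$\mathcal L_{n,V}=(\partial+a_1/\kappa)\cdots(\partial+a_n/\kappa)\,\mathcal L_V=\sum_{j\ge0}U_j\,\partial^{n-s-j}.\tag{2.6}$$

Assign to $v\,\partial^{-\lambda}$ the Riemann–Liouville kernel $v(x)(x-y)^{\lambda-1}/\Gamma(\lambda)$. We use three standard rules.

- Multiplication by $\partial+u$ acts on kernels as $\partial_x+u(x)$ from the left and as $-\partial_y+u(y)$ from the right.
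- For positive $\lambda$'s, composition of operators is convolution of kernels over $[y,x]$.
- The kernel of $(\partial+u)^\nu$ is $e^{-\int_y^xu}(x-y)^{-\nu-1}/\Gamma(-\nu)$.

Bilocal generating functions of Miura fields were used by Procházka [P].

The kernel of $\mathcal L_V$ is $(x-y)^sW/\kappa\Gamma(1+s)$. On a contracted pair, (2.2) is $\partial_x+s/(x-y)$. Hence
$$\frac{(x-y)^s}{\kappa^{n+1}\Gamma(1+s)}\,[\mathcal F(x)\cdot\mathcal E(y)]=\sum_{j\ge0}U_j(x)\frac{(x-y)^{s+j-n-1}}{\Gamma(s+j-n)}.\tag{2.7}$$
Every $U_j$ with $j>n$ occurs here with a nonzero coefficient, even when $s=0$.

*Proof of Theorem 1.1.* One Wick calculation shows that $S_i$ kills $a_i+a_{i+1}$ and $a_ia_{i+1}+\kappa\partial a_{i+1}$. It therefore kills the coefficients of $(\kappa\partial+a_1)\cdots(\kappa\partial+a_n)$. Hence it kills $\mathcal J$, $\mathcal E$, $\mathcal F$ and all the $U_j$.

By (2.4), the fields $\mathcal J,\mathcal E,\mathcal F$ lie in $\widehat{\mathfrak l}_\psi$. To see that the $U_j$ do, it suffices by (2.6) to take $n=1$. Then $\kappa U_1=\Pi(a_1+\gamma\cdot\beta)$ lies in $\mathcal A_1(V)$ by (2.4), and the other $U_j$ do by (2.7). By Lemma 2.2.1, all these fields belong to $\mathcal A_n(V)$.

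The multiplets $\mathcal E$ and $\mathcal F$ span the lowest-weight spaces of charges $1$ and $-1$. They are therefore the charged generators in (b).

Filter by polynomial degree in the $a_i$. The leading terms of $U_1,\dots,U_n$ are nonzero multiples of the elementary symmetric polynomials, which are differentially independent. So the ordered monomials in $\mathcal J,U_1,\dots,U_n$ and their derivatives are linearly independent. By (b), they span the charge-zero subspace in weights $\le n$. Thus the listed fields strongly generate $\mathcal A_n(V)$. They have the weights and parities in (b), so they generate it freely. ∎

We now use Schur–Weyl duality for superspaces [S, BR], as suggested in [CL]. It states that the invariants in $(V^*\otimes V)^{\otimes k}$ are spanned by the $k!$ complete contractions. It also states that the Schur functor $S_\lambda\mathbb C^{M|L}$ is nonzero exactly when $\lambda_{M+1}\le L$, and that the nonzero ones are pairwise nonisomorphic simple modules.

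**2.3.1. Lemma.** *For $n\ge0$, the space $Y_n(V)$ is spanned by ordered monomials in $U_1,\dots,U_n$ and their derivatives, applied to the classes of completely contracted monomials in derivatives of $\mathcal F$ and $\mathcal E$. In weights $\le n$, the monomials in the $U_j$ suffice. For $V=\mathbb C^{M|L}$, the character is*
$$\prod_{j=1}^n\prod_{i\ge j}\frac1{1-q^i}\ \sum_{\lambda_{M+1}\le L}q^{(n+1)|\lambda|}s_\lambda(1,q,q^2,\dots)^2.\tag{2.8}$$

*Proof.* By Theorem 1.1, or directly if $n=0$, symmetrization identifies the $\mathfrak g$-module $\mathcal A_n(V)/\mathfrak g_-\mathcal A_n(V)$ with the free supercommutative algebra on the derivatives of $U_1,\dots,U_n,\mathcal E,\mathcal F$. Take invariants and apply the Cauchy formula. ∎

By diagonal slicing [OR], (2.8) counts plane partitions whose entry at $(M+1,M+n+1)$ is at most $L$. These are the plane partitions with a pit of [BFM].

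## 3. Miura algebras from cosets

### 3.1. Generators of the coset

The projection $\Pi$ does not respect products, so Lemma 2.3.1 does not yet show that the $U_j$ generate $Y_n(V)$. We close this gap with a Fuchs-type count of residues for (2.2).

Let $I_k=((V^*\otimes V)^{\otimes k})^{\mathfrak g}$. Each $\Omega_{ij}$ is a transposition or minus a contraction, so it has integer eigenvalues. Moreover, $\sum_{j\ne i}\Omega_{ij}=-t$ on $I_k$. We let the $\Omega_{ij}$ act on $I_k^*$ by duality.

**3.1.1. Lemma.** *Let $\mathcal N\subset I_k^*\otimes\mathbb C(z_1,\dots,z_{2k})$ be a $\mathbb C(\mathbf z)$-subspace stable under all $\nabla_i$. Then $\mathcal N=\mathcal N_0\otimes\mathbb C(\mathbf z)$, where $\mathcal N_0\subset I_k^*$ is stable under all $\Omega_{ij}$.*

*Proof.* Let $m=\dim\mathcal N$, and let $p$ span $\bigwedge^m\mathcal N$ and have coprime polynomial entries. Then $\nabla_ip=r_ip$ for a rational function $r_i$. By coprimality, $r_i\prod_{j\neq i}(z_i-z_j)$ is a polynomial. Also $r_i=O(1/z_i)$ at infinity. Hence $r_i=\sum_jr_{ij}/(z_i-z_j)$.

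Since $p$ does not vanish identically on $z_i=z_j$, the residue $r_{ij}$ is an eigenvalue of $-\Omega_{ij}/\kappa$ on $\bigwedge^mI_k^*$. Comparing leading terms at infinity gives
$$\deg_{z_i}p=\sum_jr_{ij}-mt/\kappa\in\kappa^{-1}\mathbb Z.$$
As $\kappa$ is irrational, this degree is zero. So $p$ is constant, and $\mathcal N=\mathcal N_0\otimes\mathbb C(\mathbf z)$. Taking residues in (2.2) shows that $\mathcal N_0$ is stable under each $\Omega_{ij}$. ∎

**3.1.2. Lemma.** *The fields $U_j$, $j\ge1$, generate $Y_n(V)$.*

*Proof.* Let $Y'$ be the subalgebra they generate. For a homogeneous functional $f$ on $Y_n(V)$ that vanishes on $Y'$, consider the $I_k^*$-valued rational function
$$F=f\bigl[\mathcal F(x_1)\mathcal E(y_1)\cdots\mathcal F(x_k)\mathcal E(y_k)\bigr].$$
By Lemma 2.3.1, it suffices to prove that $F=0$ for all such $f$ and all $k$. We use induction on $k$, the case $k=0$ being clear.

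Let $\mathcal N$ be the $\mathbb C(\mathbf x,\mathbf y)$-span of the functions $\tilde F=f[G_1(x_1)H_1(y_1)\cdots G_k(x_k)H_k(y_k)]$. Here each $G_i$ is a power of $\nabla$ applied to $\mathcal F$, and each $H_i$ is a power of $\nabla$ applied to $\mathcal E$. By (2.2), Lemma 3.1.1 applies to $\mathcal N$.

We need a formula for $\Pi$ that does not depend on these powers. Let $\delta\in V^*\otimes V$ be the contraction tensor. There are invariant elements $\rho_m\in U(\mathfrak g_-)\otimes V^*\otimes V$ of weight $m$, with $\rho_0=\delta$, such that
$$\Pi\bigl(H(\zeta)\cdot G\bigr)=\sum_{m\ge0}\zeta^m\rho_m\bigl(H(\zeta)G\bigr)\tag{3.1}$$
for all primary multiplets $G$ and $H$ of types $V^*$ and $V$.

To see this, consider the module $\mathcal T=V^*\otimes V[z,z^{-1}]/V[z]$ over $\mathfrak g[z]$, with $V^*$ evaluated at $z=0$. Multiplication by $z$ is an endomorphism of $\mathcal T$. In the induced module we therefore have $\Pi(\delta z^j)=\sum_m\rho_mz^{j+m}$, with $\rho_m$ independent of $j$. For large $l$, the assignment $z^j\mapsto H_{(j+l)}G$ defines a $\mathfrak g[z]$-homomorphism from $\mathcal T$. Now Lemma 2.1.1 gives (3.1).

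Take $G=G_1$ and $H=H_1$. By (2.7) and (2.2), each coefficient $w$ of (3.1) belongs to $Y'$. The functionals $f\circ w_{(l)}$ also vanish on $Y'$. The induction hypothesis thus gives
$$f\bigl[w(x_1)\ G_2(x_2)\cdot H_2(y_2)\cdots G_k(x_k)\cdot H_k(y_k)\bigr]=0.$$
Insert the right-hand side of (3.1) and remove the current modes using (2.1). With $\zeta=y_1-x_1$, the result is $\langle\tilde F,\Psi\rangle=0$, where
$$\Psi=\delta^{\otimes k}+O(\zeta)\ \in\ I_k\otimes\mathbb C(x_1,x_2,y_2,\dots,x_k,y_k)[[\zeta]].$$
The series $\Psi$ is the same for every $\tilde F$.

So $\mathcal N$ annihilates $\Psi$, and the constant subspace $\mathcal N_0$ annihilates $\delta^{\otimes k}$. This subspace is stable under transpositions of the factors $V$, so it annihilates all complete contractions. They span $I_k$. Hence $\mathcal N_0=0$ and $F=0$. ∎

### 3.2. Splitting $V$

Let $V=V'\oplus V''$, with superdimensions $t'$ and $t''$. Let $\mathcal P$ be the tensor product of the $BC$ system with $\mathcal A_0(V'')\otimes\mathcal A_0(V')$. We combine the Wakimoto realization with a gauge transformation. This idea is taken from the treatment of principal W algebras in [ACL].

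The automorphism $\tau=\exp(-\oint\gamma''C\beta')$ of $\mathcal P$ acts by
$$B\mapsto B-\beta'\gamma'',\qquad\beta''\mapsto\beta''-C\beta',\qquad\gamma'\mapsto\gamma'+\gamma''C,$$
and fixes the other generators. Let $\Phi:\mathcal A_0(V)\to\mathcal P$ be (2.3) followed by $\tau$. Then
$$\hat{\mathcal J}:=\Phi(\mathcal J)=\begin{pmatrix}\mathcal J'+BC&B\\ \mathcal J''C-C\mathcal J'-CBC-(\kappa-t)\partial C+\beta''\gamma'&\ \ \mathcal J''-CB\end{pmatrix}.\tag{3.2}$$
There is only one ordering correction in this calculation: $\tau(\beta''\gamma')$ equals the Wick product $(\beta''-C\beta')(\gamma'+\gamma''C)$ plus $\partial C$.

For $v\in Y_0(V)$, the vector $\Phi(v)$ commutes with $B$, so it contains no $C$. The field $B$ is central among vectors containing no $C$. Setting $B=0$ in $\Phi(v)$ therefore defines a homomorphism $\Delta$. By the diagonal blocks of (3.2), its image commutes with $\mathcal J'$ and $\mathcal J''$. Thus
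$$\Delta:Y_0(V)\to Y_0(V'')\otimes Y_0(V').$$

**3.2.1. Lemma.** *The map $\Delta$ is injective.*

*Proof.* Filter by the number of currents $E$, or of currents $E',E''$. The symbol $\bar v$ of $v\ne0$ is a polynomial in the supercommuting modes $X_{-l}$ of $E$, with coefficients in the $\beta\gamma$ system. By (2.3), the symbol of $\Delta v$ in the same filtration degree is obtained by setting the block off-diagonal variables in $\bar v$ to zero.

Suppose that this gives zero. Let $\bar v_k$, with $k\geq1$, be the lowest nonzero component of $\bar v$ with respect to degree in the off-diagonal variables. Let $l$ be the largest number such that an off-diagonal variable $X'_{-l}$ occurs in $\bar v_k$.

For off-diagonal $X$, the $(l-1)$th mode of the corresponding component of $\mathcal J$ kills $\bar v$. The part of this equation of degree $k-1$ is
$$\sum_{X'}[X,X']_{-1}\,\frac{\partial\bar v_k}{\partial X'_{-l}}=0,$$
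where $X'$ runs over an off-diagonal basis. The matrix $([X,X']_{-1})$ is invertible at the point given by the functional $\operatorname{str}(\mathrm{id}_{V'}\,\cdot\,)$. It is therefore injective over the polynomial superalgebra. So all these derivatives vanish, contrary to the choice of $l$. ∎

**3.2.2. Lemma.** $\Delta\mathcal L_V=\mathcal L_{V''}\,\mathcal L_{V'}$.

*Proof.* We work in $\mathcal P/\mathfrak g_-\mathcal P$, with $\mathfrak g$ acting through $\hat{\mathcal J}$. Any term containing a creation mode of $B$ has class zero. Hence $[\Phi v]=[\Delta v]$ for $v\in Y_0(V)$. For the same reason, negative modes of $\mathcal J'$ and $\mathcal J''$ send $\mathcal A_0(V'')\otimes\mathcal A_0(V')$ into $\mathfrak g_-\mathcal P$.

The space $Y_0(V'')\otimes Y_0(V')$ injects into this quotient. Indeed, filter $\mathcal P$ by the charge in $\mathcal A_0(V'')$. All terms of (3.2) preserve this charge except $\beta''\gamma'$, which raises it. A nonzero vector of $Y_0(V'')\otimes Y_0(V')$ becomes a nonzero primary vector in $\mathcal P_{\ge0}/\mathcal P_{>0}$. By Lemma 2.1.1, $\Pi$ does not kill it.

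Put $u(z)=[\gamma''(x)C(z)\beta'(y)]$, a power series in $x,y,z$. The formulas for $\tau$ give
$$[\Phi(\gamma'(x)\cdot\beta'(y))]=W'(x,y)+u(x),\qquad[\Phi(\gamma''(x)\cdot\beta''(y))]=W''(x,y)-u(y).$$
Therefore
$$\Delta W=W'+W''+u(x)-u(y).\tag{3.3}$$

With summation over $b$ and $j$, the lower-left block of (3.2) can be rewritten as
$$\hat{\mathcal J}_{ai}=(\hat{\mathcal J}_{ab})_{-1}C_{bi}-(\hat{\mathcal J}_{ji})_{-1}C_{aj}+(CBC)_{ai}-\kappa\,\partial C_{ai}+\beta''_a\gamma'_i.$$
Evaluate $\sum_{a,i}[\hat{\mathcal J}_{ai}(z)\gamma''_a(x)\beta'_i(y)]$ by (2.1), once directly and once using this expression. The term $CBC$ contributes zero. We obtain
$$\begin{aligned}\Bigl(\kappa\partial_z+\frac{t''}{z-x}+\frac{t'}{z-y}\Bigr)u(z)={}&W''(x,z)\,W'(z,y)-\frac{t''}{x-z}\bigl(W'(x,y)+u(x)\bigr)\\&-\frac{t'}{z-y}\bigl(W''(x,y)-u(y)\bigr).\end{aligned}\tag{3.4}$$

Move the terms with $u(x)$ and $u(y)$ to the left. Both sides are then power series. The operator on the left is $\mathbb C[x,y]$-linear and homogeneous of degree $-1$. It sends $z^m$ to $(\kappa m+t)z^{m-1}$ plus lower powers of $z$, and $\kappa m+t\ne0$ for $m\ge1$. So (3.4) determines $u(x)-u(y)$.

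Now keep the $w'_k$ and $w''_k$ fixed and treat $t',t''$ as complex parameters. Equation (3.4) remains solvable whenever all $\kappa m+t\neq0$. The coefficients of $u(x)-u(y)$ are rational in $t',t''$ and regular at the given integers. By (2.5) and (3.3), the lemma is an identity of rational functions of these parameters. It suffices to prove it when $s'=t'/\kappa$ and $s''=t''/\kappa$ are positive real numbers.

In that case, multiply (3.4) by $(x-z)^{s''}(z-y)^{s'}$ and integrate termwise over $[y,x]$. The left-hand side is a total derivative and gives zero. The last two terms give equal beta integrals. Using (3.3), we find
$$\int_y^x(x-z)^{s''}(z-y)^{s'}\,W''(x,z)W'(z,y)\,dz=\kappa\,\frac{\Gamma(1+s')\Gamma(1+s'')}{\Gamma(1+s)}\,(x-y)^s\,\Delta W.$$
This says that the kernel of $\Delta\mathcal L_V$ is the convolution of the kernels of $\mathcal L_{V''}$ and $\mathcal L_{V'}$. ∎

### 3.3. Realizations

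The operator (1.1) is unchanged by a common rescaling of all $h_c$ and $a_i$. Any statement proved for all irrational $\psi$ therefore holds for all triples with $h_1+h_2+h_3=0$ and irrational ratios. In particular, it remains true when the three letters are renamed.

**3.3.1. Lemma.** *Let $N\ge M$, $n=N-M$ and $V=\mathbb C^{M|L}$. For every word $\mathbf c$ as in Theorem 1.2, there is an isomorphism $Y_n(V)\to\mathcal M_{\mathbf c}$ sending $\mathcal L_{n,V}$ to $\mathcal L_{\mathbf c}$.*

*Proof.* By A.1, there is an embedding $Y_0(\mathbb C^{0|1})\to\pi_1$ sending $\mathcal L_{\mathbb C^{0|1}}$ to $\mathcal L_1$. By A.2, there are embeddings of $Y_0(\mathbb C^{1|0})$ in $\pi_{32}$ and in $\pi_{23}$, sending $\mathcal L_{\mathbb C^{1|0}}$ to $\mathcal L_{32}$ and to $\mathcal L_{23}$.

First suppose that $\mathbf c$ is $3^n$ followed by blocks $1$ and $32$ in any order. Split $V$ into lines accordingly. Lemmas 3.2.1 and 3.2.2 give an embedding
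$$Y_n(V)\subset\pi_{3^n}\otimes Y_0(V)\to\pi_{\mathbf c},\qquad\mathcal L_{n,V}\mapsto\mathcal L_{\mathbf c}.$$
Its image is $\mathcal M_{\mathbf c}$ by Lemma 3.1.2.

Next, the two embeddings of $Y_0(\mathbb C^{1|0})$ give an isomorphism
$$R:\mathcal M_{3c}\to\mathcal M_{c3},\qquad\mathcal L_{3c}\mapsto\mathcal L_{c3},\tag{3.5}$$
for $c=2$. Exchanging the letters $1$ and $2$ gives it for $c=1$. Applied to two adjacent tensor factors, $R$ carries the Miura operator of a word to that of the transposed word. Every word with $N\ge M$ can be brought to the form already treated by moving its letters $3$. ∎

### 3.4. Triality

The letter $3$ is distinguished in (1.1). Let $\mathcal M^{(b)}_{\mathbf c}\subset\pi_{\mathbf c}$ be the algebra obtained by using $h_b$ in place of $h_3$ in the denominators of (1.1). We show that it does not depend on $b$. For ordinary $\mathcal W_n$ algebras, the first step is known; see [ALY].

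**3.4.1. Lemma.** *For every word, $\mathcal M^{(b)}_{\mathbf c}$ is generated by the first three coefficients $U_1,U_2,U_3$ of its Miura operator.*

*Proof.* We may take $b=3$. Fix $j\ge3$. We show that $U_{j+1}$ lies in the subalgebra $\mathcal B$ generated by $U_1,\dots,U_j$.

First assume that $N-M\ge j+1$. Define the symbol of a vector of weight $k$ in $\pi_{\mathbf c}$ to be its part of degree $k$ in the $a_i$. Symbols are multiplicative under normal-ordered products, and derivatives have symbol zero. Put $p_k=\sum_ih_{c_i}a_i^k$. The symbol of $U_k$ is a nonzero multiple of $p_k$ plus a polynomial in $p_1,\dots,p_{k-1}$. The polynomials $p_1,\dots,p_{j+1}$ are algebraically independent, since their Jacobian matrix is of Vandermonde type.

Choose $v,w\in\mathcal B$ with symbols $p_3$ and $p_j$. Only single contractions contribute to the symbol of $v_{(1)}w$, which is $-3j\,h_1h_2h_3\,p_{j+1}$. By Lemmas 2.3.1 and 3.3.1, $v_{(1)}w$ is a multiple of $U_{j+1}$ plus a normal-ordered differential polynomial in $U_1,\dots,U_j$. By algebraic independence, the multiple is nonzero. Hence $U_{j+1}\in\mathcal B$.

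For an arbitrary word, apply this to $3^m\mathbf c$ with $m$ large. The first $j$ coefficients of $\mathcal L_{3^m}\mathcal L_{\mathbf c}$ lie in $\pi_{3^m}\otimes\mathcal B$, so the next one does too. That coefficient is congruent to $1\otimes U_{j+1}$ modulo $\pi_{3^m}\otimes\mathcal B$. Thus $U_{j+1}\in\mathcal B$. ∎

**3.4.2. Lemma.** $\mathcal M^{(1)}_{\mathbf c}=\mathcal M^{(2)}_{\mathbf c}=\mathcal M^{(3)}_{\mathbf c}$.

*Proof.* Put $\epsilon=h_b$ and
$$\begin{gathered}J=\epsilon^2U_1,\qquad T=\epsilon^3(U_1^2-2U_2)-\epsilon\,\partial J,\\ Z=\epsilon^4(U_1^3-3U_1U_2+3U_3)-\tfrac32\epsilon\,\partial T-\epsilon^2\partial^2J.\end{gathered}$$
Multiplication by the linear field $U_1$ is the operator $(U_1)_{(-1)}$. So $J,T,Z$ generate $\mathcal M_{\mathbf c}^{(b)}$, by Lemma 3.4.1.

For a single letter $c$, expanding (1.1) gives
$$J=h_ca,\qquad T=h_ca^2-h_c^2\partial a,\qquad Z=h_ca^3-3h_c^2a\,\partial a+\tfrac12h_c^3\partial^2a.$$
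For a concatenation $\mathbf a\mathbf b$, let $\Sigma$ be the sum of the $h_c$ over the letters of $\mathbf a$. Multiplying the two operators gives
$$\begin{gathered}J=J_{\mathbf a}+J_{\mathbf b},\qquad T=T_{\mathbf a}+T_{\mathbf b}-2\Sigma\,\partial J_{\mathbf b},\\ Z=Z_{\mathbf a}+Z_{\mathbf b}-3J_{\mathbf a}\partial J_{\mathbf b}-\tfrac32\Sigma\,\partial T_{\mathbf b}+\tfrac32\Sigma^2\partial^2J_{\mathbf b}.\end{gathered}$$
None of these expressions involves $\epsilon$. ∎

*Proof of Theorem 1.2.* By Lemma 3.4.2, $\mathcal M_{\mathbf c}$ is unchanged when the letters and the parameters $h_1,h_2,h_3$ are permuted together. Since $\psi=-h_2/h_1$, the transpositions $(12)$ and $(23)$ send $\psi$ to $1/\psi$ and $1-\psi$. Lemma 3.3.1 gives the first assertion for $N\ge M$, and the transposition $(23)$ gives it for $N<M$. Triality follows from the same symmetry. ∎

All these isomorphisms are defined over $\mathbb Q(\psi)$, so triality also holds with $\psi$ an indeterminate.

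## 4. Miura algebras from $\mathcal U_qs\ell(N|L)$

We now prove Theorem 1.3. Let $K_{\mathbf c}\subset\pi_{\mathbf c}$ be the joint kernel of the screenings (1.2). By Lemma 3.4.2, the assertion $K_{\mathbf c}=\mathcal M_{\mathbf c}$ is invariant under renaming the letters.

### 4.1. Words of length two

For the word $33$, the assertion follows from Lemmas 2.2.1 and 3.3.1 with $V=0$. For $31$ and $13$, it is A.2 after renaming. Hence
$$\ker S_i=\pi_{c_1\dots c_{i-1}}\otimes\mathcal M_{c_ic_{i+1}}\otimes\pi_{c_{i+2}\dots c_r}.$$
Thus $\mathcal M_{\mathbf c}\subset K_{\mathbf c}$ for every word. It remains to compare characters. By Theorem 1.2, the character of $\mathcal M_{\mathbf c}$ does not depend on the order of the letters.

### 4.2. Maximally asymmetric realizations

Take commutants in Lemma 2.2.1 with $V=\mathbb C^{0|L}$, and embed $Y_0(V)$ in $\pi_{1^L}$ as in Lemma 3.3.1. For $N\geq1$, this gives
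$$\mathcal M_{3^N1^L}=\bigl(\pi_{3^{N-1}}\otimes\mathcal M_{31^L}\bigr)\cap\bigcap_{i<N}\ker S_i.\tag{4.1}$$
For $L=0$ and $L=1$, this proves the assertion for $3^N$ and $3^N1$. Renaming gives it for $1^L$ and $1^L3$.

The map $a_i\mapsto-a_{r+1-i}$ identifies the screening kernels of a word and its reverse. Comparing characters gives the assertion for $31^L$. Substituting this into (4.1) gives it for every word $3^N1^L$.

### 4.3. Other realizations

By 4.2 and A.3, the assertion holds for all words of length three. Suppose that $c_i\ne c_{i+1}$, and let $\mathbf c'$ be the word with these two letters transposed. By 4.1, the isomorphism (3.5), or its inverse, applied in positions $i,i+1$ is defined on $K_{\mathbf c}$. Its image is killed by $S_i$.

This map also carries the Miura algebra of each three-letter subword containing these positions onto that of the transposed subword. These Miura algebras are the corresponding screening kernels. So the image of $K_{\mathbf c}$ is killed by $S_{i\pm1}$. The remaining screenings act on other tensor factors.

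Thus $K_{\mathbf c}$ embeds in $K_{\mathbf c'}$, preserving weights. Repeating this, we embed $K_{\mathbf c}$ in $K_{3^N1^L}$, which has the character of $\mathcal M_{\mathbf c}$. Theorem 1.3 follows. ∎

## 5. Conclusions

The coset and the free-field algebra are linked by a single operator. On the coset side, its kernel is the projected product $\mathcal F(x)\cdot\mathcal E(y)$. On the free-field side, it is the Miura operator.

Our results concern commutants at irrational levels. We do not treat rational levels, where Lemma 2.1.1 fails. We also do not compare the commutant with the BRST version of the coset in [GR]. For words containing all three letters, it remains to find screening conditions that cut out exactly $\mathcal M_{\mathbf c}$.

## Appendix A. The lower $Y_{L,M,N}$ algebras

Here $(\ ,\ )$ denotes the coefficient of the double pole of two currents, and $\xi=\partial\Xi$. When $V$ is a line, $E$ and $\mathcal J$ denote the currents of $\mathrm{id}_V$. On a vacuum Fock space, $\Pi$ replaces each current by its orthogonal projection to $\mathcal J^\perp$.

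### A.1. $Y_{1,0,0}$

Let $V=\mathbb C^{0|1}$, so that $s=-1/\kappa$ and $(E,E)=-\psi$. Bosonize the fermions with $\beta=e^{\Xi}$ and $(\xi,\xi)=1$. Then $\mathcal J=E+\xi$. The projection of $\xi$ is $a/\kappa$, where $a=\kappa\xi+\mathcal J$ and $(a,a)=-h_2h_3$. Hence
$$W=-(x-y)^{-1}e^{-\int_y^xa/\kappa},\qquad\mathcal L_V=(\partial+a/\kappa)^{1/\kappa}=\mathcal L_1.$$

### A.2. $Y_{0,1,1}$

Let $V=\mathbb C^{1|0}$, so that $s=1/\kappa$. Take currents with $(Q,Q)=(Q,\xi)=1$ and $(\xi,\xi)=0$. The $\beta\gamma$ system has the two bosonizations
$$(\beta,\gamma)=(e^\Xi,\ Qe^{-\Xi})\qquad\text{and}\qquad(\beta,\gamma)=(Qe^\Xi,\ e^{-\Xi}).$$
Their images are the kernels of $\oint e^{\int Q}$ and $\oint e^{-\int Q}$, respectively, in the sum of the Fock spaces of the $e^{m\Xi}$, $m\in\mathbb Z$ [FMS, FF].

In both cases $\mathcal J=E+Q-\xi$. The currents $a=\kappa\xi-\mathcal J$ and $\tilde a=a+Q$ form an orthogonal basis of $\mathcal J^\perp$, with $(a,a)=-h_1h_3$ and $(\tilde a,\tilde a)=-h_1h_2$. The first bosonization gives
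$$W=\Bigl(\frac1{x-y}+Q(x)\Bigr)e^{-\int_y^xa/\kappa},$$
and the second gives the same expression with $Q(y)$. By the rules in 2.3, $\mathcal L_V$ becomes, respectively,
$$(\partial+\tilde a/\kappa)(\partial+a/\kappa)^{-\psi/\kappa}=\mathcal L_{32},\qquad(\partial+a/\kappa)^{-\psi/\kappa}(\partial+\tilde a/\kappa)=\mathcal L_{23}.$$
By Lemma 3.1.2, each of $\mathcal M_{32}$ and $\mathcal M_{23}$ is therefore the kernel of $\oint\exp\bigl(h_1^{-1}\int(a_1-a_2)\bigr)$.

### A.3. $Y_{0,1,2}$ in the symmetric realization

Consider the word $323$, with screenings formed using $h_1$. We show that their joint kernel is $\mathcal M_{323}$. Renaming then gives Theorem 1.3 for $313$ and $131$.

Use the second bosonization in $\mathcal P=\pi_3\otimes\mathcal A_0(\mathbb C^{1|0})$. By A.2, $\ker S_2$ is the commutant of $\mathcal J$ in $\mathcal P$. The momentum $\alpha=a_1-a_2$ of $S_1$ satisfies $(\alpha,\alpha)=(\alpha,\xi)=1$, so $S_1$ is defined on all of $\mathcal P$. It kills $\mathcal J$, $\mathcal E=Qe^\Xi$ and $\mathcal F=\alpha e^{-\Xi}$, which generate $\mathcal A_1(\mathbb C^{1|0})=\widehat{g\ell}(2)_\psi$. It does not kill $\gamma$.

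By Lemma 2.1.1 and a comparison of characters, the $\widehat{g\ell}(2)_\psi$-module $\mathcal P$ is induced from $\mathbb C[\gamma]$. The primary vectors of $\ker S_1$ form a subspace of $\mathbb C[\gamma]$ that is stable under $\partial/\partial\gamma$ and contains $1$ but not $\gamma$. This subspace is $\mathbb C$. Hence the kernel of $S_1$ in $\mathcal P$ is $\widehat{g\ell}(2)_\psi$. Taking commutants of $\mathcal J$ and using Lemma 3.1.2 finishes the proof.

### A.4. $Y_{1,1,1}$

The natural three-letter extension of (1.2) uses $h_b$ with $b\ne c_i,c_{i+1}$, as in [PR]. For the word $123$, the joint kernel of these two screenings is strictly larger than $\mathcal M_{123}$. Three consecutive distinct letters are also singled out in [AFHL], where a dressed fermionic screening is attached to them.

The two momenta are linearly independent, and all their scalar products equal $1$. After an isometry, they are $Q$ and $\xi+\chi$, where $\chi$ is a unit current orthogonal to $Q$ and $\xi$. Let $\theta,\bar\theta=e^{\pm\int\chi}$. Then $\ker S_1$ is the product of the neutral parts of the $\beta\gamma$ and $\theta\bar\theta$ systems, and $S_2=\oint\beta\theta$.

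Give these four fields weight $\frac12$. In weight $3$, the space $\ker S_1$ has dimension $3+2+3+6=14$. The operator $S_2$ maps it to the sector with the charges of $\beta\theta$, which has dimension $2+2+4=8$. We have $S_2^2=0$, while $S_2$ does not kill the vector $\beta\bar\theta\theta\,\partial\theta$ of that sector. So the rank of $S_2$ is at most $7$, and the joint kernel has dimension at least $7$ in weight $3$. By (2.8), the weight-$3$ subspace of $Y_{1,1,1}$ has dimension $6$.
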